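\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Alphathm}{Theorem}
\newtheorem{Alphacor}[Alphathm]{Corollary}
\renewcommand{\theAlphathm}{\Alph{Alphathm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\H{{\mathbb H}}
\def\cG{{\mathcal G}}
\def\cV{{\mathcal V}}
\def\cC{{\mathcal C}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\bX{{\mathbf X}}
\def\bY{{\mathbf Y}}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\def\dev{\mathrm{dev}}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Flexible cone-manifolds]{Flexible 3--dimensional hyperbolic cone-manifolds with cone angles in any interval above $2\pi$}
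\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Hodgson and Kerckhoff, a closed hyperbolic cone-manifold of dimension 3 without vertices and with cone angles at most $2\pi$ cannot be deformed while its angles are kept fixed. Izmestiev found examples with larger angles that can be deformed to first order.

We show that actual deformations exist, and that they exist immediately above $2\pi$. For every open interval $J\subset(2\pi,\infty)$ there is a closed cone-manifold without vertices, with all cone angles in $J$, that belongs to a non-trivial smooth family of hyperbolic cone metrics. These metrics all coincide near the singular locus.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Hyperbolic cone-manifolds}
Let $M$ be a closed orientable 3--manifold and $\Sigma\subset M$ a link. A \emph{hyperbolic cone metric} on $(M,\Sigma)$ is hyperbolic on $M\setminus\Sigma$, and near each component of $\Sigma$ has the form
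$$
dr^2+\sinh^2 r\,d\theta^2+\cosh^2 r\,dz^2,\qquad \theta\in\R/\alpha\Z .
$$
The number $\alpha$ is the \emph{cone angle} of the component. As the singular locus is a link rather than a graph, one speaks of a cone-manifold \emph{without vertices}.

A cone-manifold is \emph{locally rigid} if all nearby cone metrics with the same angles are isometric to it. It is \emph{infinitesimally rigid} if every first-order deformation that preserves the angles is trivial.

\subsection{Known results on rigidity and flexibility}
Hodgson and Kerckhoff \cite{HK98} proved that a closed cone-manifold without vertices is infinitesimally and locally rigid if its cone angles are at most $2\pi$. The bound on the angles can be traded for a lower bound on the tube radius of $\Sigma$, see \cite{HK08}. For angles less than $2\pi$, vertices were allowed by Mazzeo and Montcouquiol \cite{MM11} and by Weiss \cite{Wei13}. Kojima \cite{Koj98} proved global rigidity for angles at most $\pi$; an obstacle to extending his method was found by Yoshida \cite{Yos}.

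In the other direction, Casson \cite{Cas98} gave an infinitesimally flexible example with vertices. The closest predecessor of this paper is the work of Izmestiev \cite{Izm11}. He constructed infinitesimally flexible cone-manifolds without vertices, among them one whose angles all exceed $2\pi$, and also pairs of nearby non-isometric cone-manifolds with equal angles. Two questions remain after his work. Can a cone-manifold without vertices be deformed continuously with fixed angles? And does rigidity, even infinitesimal, persist up to some bound larger than $2\pi$? We have not found an answer to either in the literature. (For \emph{spherical} cone-manifolds, continuous deformations are known \cite{Kol}.)

\subsection{Results of the present paper}
One theorem answers both questions.

\begin{Alphathm}\label{thm:A}
Let $J\subset(2\pi,\infty)$ be a non-empty open interval. There exist a closed connected orientable 3--manifold $M$, a link $\Sigma\subset M$, and a smooth family $g_t$ of hyperbolic cone metrics on $(M,\Sigma)$, defined for $t$ near $0$, such that
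\begin{enumerate}
\item all cone angles lie in $J$;
\item $g_t=g_0$ on a fixed neighborhood of $\Sigma$;
\item as $t$ ranges over any neighborhood of $0$, the metrics $g_t$ represent uncountably many isometry classes.
\end{enumerate}
\end{Alphathm}

So the angles, lengths and twists of the singular components are all constant in the family. The case $J=(2\pi,2\pi+\epsilon)$ shows that the bound of Hodgson and Kerckhoff is optimal. Together with their theorem we obtain the following.

\begin{Alphacor}\label{cor:B}
Let $J\subset(0,\infty)$ be an open interval. All closed orientable hyperbolic cone-manifolds without vertices and with cone angles in $J$ are locally rigid if and only if $J\subset(0,2\pi)$. The same holds for infinitesimal rigidity.
\end{Alphacor}

We glue $M$ from ideal polyhedra whose vertices move with $t$, so that the faces whose shape depends on $t$ are matched in pairs. Section \ref{sec:Blocks} sets up this matching problem. Section \ref{sec:Convert} shows how to manufacture the pieces we need from just two, without creating singular edges that move. In Section \ref{sec:Octa} we prove that the matching problem has a solution. Otherwise the Hahn--Banach theorem yields a non-zero invariant which is non-negative on all pieces, and a twisted octahedron forces this invariant to vanish. Section \ref{sec:Angles} moves the cone angles into $J$ by a modification away from the support of the deformation.

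The proof gives no explicit example, and $\Sigma$ has many components. We do not know whether $\Sigma$ can be a knot, or whether all angles can be exactly equal to a prescribed number.

\subsection{Sources of the methods}
The use of Sch\"onhardt's octahedron \cite{Sch28}, and the passage to a cone-manifold by truncating hyperideal vertices and doubling twice, come from \cite{Izm11}. The five-term relation is the basic tool in the theory of scissors congruence \cite{DS82}. Producing a positive cycle by the Hahn--Banach theorem is an idea familiar from \cite{Sul76}. Section \ref{sec:Angles} combines the circle packing method of Brooks \cite{Bro85,Bro86} with the reflection group construction \cite{Dav83}.

\section{Cone-manifolds glued from moving polyhedra}\label{sec:Blocks}
\subsection{Frames and motions}
We identify $\partial\H^3$ with $\C\cup\{\infty\}$. Let $\cG$ be the group of germs at $t=0$ of holomorphic maps $\C\to\mathrm{PSL}(2,\C)$. A \emph{frame} is an element $v\in\cG$. Its \emph{position} is the point $v(0)\infty$, and its \emph{motion} is $m_v(t)=v(t)v(0)^{-1}$. A frame is \emph{static} if $m_v=1$. A set of frames is \emph{rigid} if they all have the same motion, and \emph{moving} otherwise. A \emph{congruence} is left multiplication by some $\lambda\in\cG$. It conjugates the \emph{relative motion} $m_v^{-1}m_w$ by $\lambda(0)$.

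The vertices of our ideal triangles and polyhedra will be frames. All geometric statements refer to their positions. If we specify only the position and the motion of a new vertex, then any such frame will do. Positions that are specified only approximately are chosen generically.

For $q,r\in\C$ put
$$
m_{q,r}(t)\colon z\mapsto\frac{z-qrt}{tz+1-(q+r)t},\qquad
d_{q,r}(t)\colon \zeta\mapsto\frac{1-qt}{1-rt}\,\zeta .
$$
The motion $m_{q,r}=m_{r,q}$ fixes $q$ and $r$ and sends $\infty$ to $1/t$. If $q\ne r$, then for each $v\in\C\setminus\{0\}$ the substitution
\begin{equation}\label{eqn:Coord}
z=q+(r-q)\frac{\zeta}{\zeta-v}
\end{equation}
turns $d_{q,r}$ into $m_{q,r}$. The motion $m_{0,0}$ is $1/z\mapsto 1/z+t$; we call it and its conjugates \emph{parabolic}. Comparing fixed points and multipliers gives
\begin{equation}\label{eqn:Quot}
m_{q,c}^{-1}\,m_{r,c}\colon z\mapsto c+\frac{1-qt}{1-rt}\,(z-c).
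\end{equation}

A motion is \emph{elementary} if it is conjugate, by a constant, to $m_{0,0}$ or to some $m_{q,r}$ with $q\neq r$. The inverse of an elementary motion $m$ is elementary, and the centralizer of $m$ in $\mathrm{PSL}(2,\C)$ is transitive on the points not fixed by $m$. So for each such point $p$ there is a coordinate in which $p=\infty$ and $m=m_{q,r}$. This \emph{normal coordinate} is determined by $m(t)p=1/t$. The normal coordinate $s$ of a point $x\ne p$ is called the \emph{parameter} of the geodesic $xp$. Thus $m(1/s)p=x$.

\subsection{Blocks}
\begin{dfn}
Let $B$ be an oriented 3--dimensional hyperbolic cone-manifold with boundary, possibly disconnected, glued from finitely many convex polyhedra of finite volume. Call its ends \emph{vertices}. Assume that the boundary is tiled by ideal triangles, the \emph{faces}, and that the singular locus consists of disjoint interior geodesics that join vertices and have cone angles in $2\pi\Z$. These geodesics and the sides of the faces are the \emph{edges}.

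We call $B$ a \emph{block} if each component is equipped with a homomorphism $\rho\colon\pi_1(B)\to\cG$ whose value at $t=0$ is the holonomy, and with a $\rho$-equivariant choice of frames positioned at the developed vertices of the universal cover. The relative motion along every edge must be trivial or elementary.
\end{dfn}

For example, an ideal polyhedron with triangulated boundary and suitable frames at its vertices is a block.

Let $\cV$ be the real vector space spanned by the congruence classes of oriented ideal triangles, where reversing the orientation changes the sign and rigid triangles are zero. Denote by $\partial B\in\cV$ the sum of the faces of $B$. Five frames in general position span five tetrahedra $T_i$, and they satisfy the \emph{five-term relation} $\sum\pm\partial T_i=0$.

We shall use two operations on blocks.

\smallskip\noindent\emph{Gluing.}
Suppose that a collection of moving faces has sum zero in $\cV$. After taking two copies of everything, we can pair these faces by congruences $\lambda$ that reverse their boundary orientations. Glue by the isometries $\lambda(0)$, and use the germs $\lambda$ to extend $\rho$. If the gluing closes up around an edge, then the product of the germs around it fixes a frame and so is trivial. Hence $\rho$ is well defined, the cone angle is a multiple of $2\pi$, and the result is a block.

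\smallskip\noindent\emph{Pushing out a vertex.}
Subdivide $B$ into Euclidean simplices of the Klein model, compatibly with faces and edges. Displace a vertex slightly out of the ball. This can be done equivariantly, because the stabilizer of the vertex fixes a frame and so has trivial holonomy. Adjust the subdivision points so that faces stay flat and edges stay straight. The simplices remain non-degenerate, and $\rho$ and the cone angles do not change. The polar plane of the displaced vertex cuts out a compact hyperbolic cone-surface $L$ with polygonal boundary, orthogonal to the faces and edges that it meets. Beyond $L$ lies a \emph{funnel} $L\times[0,\infty)$.

\subsection{Tubes}
The \emph{shadow} of an ideal triangle $F$ from a point $p$ is the set of all $x$ such that the geodesic $xp$ meets $F$. For $p=\infty$ it is the closed Euclidean triangle with the same vertices, which we denote by the same letter. A \emph{small triangle around} $p$ is one that becomes a very large, nearly equilateral triangle centered at $0$ when $p$ is sent to $\infty$.

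\begin{dfn}
A \emph{tube} $X=(F,F')$ is a convex ideal polyhedron with six vertices in general position and two disjoint rigid faces $F$, $F'$ whose relative motion is elementary. These are its \emph{front} and \emph{back windows}. The other six faces form its \emph{lateral surface}. We say that $X$ \emph{has motion} $m$ if $F$ is static and $F'$ has motion $m$.

An oriented geodesic \emph{threads} $X$ if it crosses transversally the interior of $F$ and then that of $F'$. A triangle $\Pi\subset\C$ threads $X$ if all geodesics from $\Pi$ to $\infty$ do. A tube or a tetrahedron, with its vertices divided into front and back ones, threads $X$ if all geodesics from a front vertex to a back vertex do.

An \emph{axial tube of type} $(q,r)$, where $q\ne r$, is a tube with motion $d_{q,r}$ threaded by the geodesic from $0$ to $\infty$.
\end{dfn}

Threading is an open condition. In particular, if $\Pi$ threads some tubes, then so does a tube $(\Pi^+,F')$ threaded by $\Pi$: take $\Pi^+$ slightly larger than $\Pi$, and $F'$ small around $\infty$. We call this a \emph{thinner} tube.

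Let $\bX=\sum X_i$ and $\bY=\sum Y_j$ be formal sums of congruence classes of tubes. A block \emph{converts $\bX$ into $\bY$} if its moving faces are partitioned into copies of the lateral surfaces of these tubes, and along these surfaces the block looks like the inside of $X_i$ and like the outside of $Y_j$, respectively. If $X_i$ is congruent to $Y_j$, we can cancel them by gluing. The lateral edges then have total angle $2\pi$, so no moving singular edge is created.

For rational combinations of tubes, write $\bX\succeq\bY$ if a positive multiple of $\bX-\bY$ equals $\bX'-\bY'$, where $\bX'$ is converted into $\bY'$ by a block \emph{without moving singular edges}. This relation is transitive and compatible with sums and positive rational multiples. The solid tube $X$ shows that $X\succeq0$. Throughout, $\eta$ denotes a positive rational number.

\subsection{Flexibility of the double}
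Call a cone-manifold \emph{bordered} if it is compact, connected and orientable, its boundary is totally geodesic, and its singular locus consists of disjoint segments that meet the boundary orthogonally at both ends.

\begin{prp}\label{prp:Double}
Let $E$ be a tube with motion $m_{0,0}$ threaded by the geodesic from $0$ to $\infty$, and suppose that $0\succeq E$. Then there is a bordered cone-manifold $D$ with a smooth family of hyperbolic cone metrics $g_t$, equal to the given metric $g_0$ outside a compact subset $W$ of the non-singular interior, such that the holonomy of some loop in $W$ has non-constant trace near $t=0$.
\end{prp}
\begin{proof}
After cancelling, we have a block that converts $0$ into $nE$ for some $n\geq 1$. Glue in $n$ solid copies of $E$, and let $B$ be a component containing one of them. All faces and all singular edges of $B$ are rigid. Push out all vertices and cut off the funnels.

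Let $N$ be the union of the boundary and the singular locus of the resulting compact manifold. The vertices belonging to one component of the preimage of $N$ in the universal cover have a common motion $m$. Near this component put $\dev_t=m(t)\circ\dev$. This is $\rho(t)$-equivariant. By a partition of unity, extend it to an equivariant map that depends smoothly on $t$ and equals $\dev$ at $t=0$. For small $t$ it is a local diffeomorphism off the singular locus. The pulled back metrics $g_t$ are hyperbolic and equal $g_0$ near $N$.

Let $D$ be the double along the truncated faces of $B$. A segment in $E$ that joins the two windows doubles to a loop. Its holonomy is the product of the reflections in the two developed windows. In the coordinate $1/z$ their planes are bounded by circles $C$ and $C'+t$. These are not lines, because a geodesic issuing from the fixed point crosses both planes. Their inversive distance is a non-constant quadratic polynomial in $t,\bar t$, so the trace is not constant.
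\end{proof}

\section{Converting tubes into tubes}\label{sec:Convert}
\subsection{Cutting one tube out of others}
A set lies \emph{in front of} (or \emph{behind}) a tube if the plane of the front (or back) window strictly separates it from the interior of the tube.

\begin{lem}\label{lem:Series}
Let $X_1,\dots,X_n$ be tubes, with $n=1$ or $2$. If $n=2$, assume that the back window of $X_1$ and the front window of $X_2$ have the same motion, and that either they coincide, or $X_2$ lies behind $X_1$ and $X_1$ in front of $X_2$. Let $Y_1,\dots,Y_k$ be disjoint tubes or tetrahedra that thread each $X_i$, with front vertices moving like the front of $X_1$ and back vertices moving like the back of $X_n$.

Then there is a block without singular edges whose boundary in $\cV$ is $\sum\partial X_i-\sum\partial Y_j$. If the $Y_j$ are tubes, it shows that $\sum X_i\succeq\sum Y_j$.
\end{lem}
\begin{proof}
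Fill the gap between $X_1$ and $X_2$, if there is one, with the convex hull of the two windows. To the front window of $X_1$ attach the convex hull of this window, the front vertices of the $Y_j$, and small triangles around these vertices. Do the same at the back. The added pieces are rigid, and together with the $X_i$ they form a ball $Q$. The planes of the windows cut $Y_j$ into convex parts, each contained in the corresponding piece. So $Y_j$ lies in the interior of $Q$, apart from its ideal vertices. Remove the interiors of the $Y_j$ from $Q$.
\end{proof}

The statement about the boundary remains true if the $Y_j$ meet in a common rigid edge or in its endpoints: cut the complement open along this edge.

Now let $Y$ be a tube with motion $m$. Choose a small static triangle $\Pi_v$ around each of its six vertices $v$, so small that the shadow of $\Pi_v$ from $v$ contains all the other vertices and the vertices of their triangles in its interior. This choice depends only on the positions of the vertices.

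\begin{lem}\label{lem:Caps}
For each back vertex $v$ of $Y$, let $X_v$ be a tube with motion $m$ threaded by the geodesics from the vertices of $\Pi_v$ to $v$. Then $\sum_vX_v\succeq Y$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:Series}, $X_v\succeq(\Pi_v,F_v)$, where $F_v$ is a much smaller triangle around $v$ with motion $m$. Take the convex hull of the front vertices of $Y$ and of all six triangles $\Pi_v$. For each back vertex $v$, attach the tube $(\Pi_v,F_v)$ to the face $\Pi_v$, and then the rigid tetrahedron spanned by $F_v$ and $v$. The union contains $Y$ in its interior. Remove $Y$.
\end{proof}

\subsection{Changing the motion}
The next lemma says that certain tubes, which we call \emph{necks}, are as cheap as we like.

\begin{lem}\label{lem:Neck}
Let $A$ be an axial tube with motion $d$, let $F$ be a static triangle in the half-plane $\re z>0$, and let $N\ge1$. If $T$ is large enough and $F'$ is a small enough triangle around $-T$ with motion $d$, then $N$ disjoint congruent copies of the tube $(F,F')$ thread $A$. In particular, $\frac1NA\succeq(F,F')$.
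\end{lem}
\begin{proof}
Let $F\subset\{\re z>a\}$ with $a>0$. The maps $z\mapsto\kappa^jz$, $j=1,\dots,N$, commute with $d$. Choose $0<\kappa<1/2$ so small that $\kappa F\subset\{\re z<a/2\}$ and all $\kappa^jF$ thread $A$. For large $T$, the geodesics from $\kappa^jF$ to $-\kappa^jT$ thread $A$. Moreover, the circle with diameter $[-T/2,a]$ separates $F\cup\{-T\}$ from its images under these maps. So the images of $(F,F')$ are pairwise separated by planes.
\end{proof}

\begin{lem}\label{lem:Change}
Let $h(t)z=c+\frac{1-qt}{1-rt}(z-c)$, and let $A$ be an axial tube of type $(q,r)$. Let $X$ be a tube with motion $m$ threaded by a triangle $\Pi$, and assume that $mh$ is elementary.
\begin{enumerate}
\item[(a)] There is a tube $X'$ with motion $mh$, threaded by $\Pi$, such that $X+A\succeq X'$.
\item[(b)] If $c\notin\Pi$ and $mh$ does not fix $\infty$, then for every $\eta$ there is such a tube with $X+\eta A\succeq X'$.
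\end{enumerate}
\end{lem}
\begin{proof}
We may assume $c=0$. For (a), dilate $A$ by a large constant and multiply its frames by $m$. It is now threaded by $\Pi$, its windows have motions $m$ and $mh$, and Lemma \ref{lem:Series} applies to $X$, $A$ and a thinner tube.

For (b), rotate so that $\Pi\subset\{\re z>2a\}$ with $a>0$. Let $F$ be close to the triangle with vertices $a\pm iH$ and $H$, where $H$ is large. Take a neck $(F,F')$ from Lemma \ref{lem:Neck} with $N>1/\eta$, and multiply its frames by $m$. It lies behind $X$, and $X$ lies in front of it. Fix $\Pi^+$ slightly larger than $\Pi$. For large $T$ the geodesics from $\Pi^+$ to $-T$ thread $X$ and the neck. Hence $X+\eta A\succeq X''=(\Pi^+,F'')$, where $F''$ is small around $-T$ and has motion $mh$.

The centralizer of $mh$ contains a constant $g$ with $g\infty=-T$, and $g\to1$ as $T\to\infty$. So for large $T$ the tube $X'=g^{-1}X''$ is threaded by $\Pi$.
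\end{proof}

\subsection{Removing moving singular edges}
\begin{lem}\label{lem:Remove}
Let a block $B$ convert $\bX$ into $\bY$, and assume that no moving singular edge of $B$ ends at a vertex of a moving face. Then there is a finite list of types such that
$$
\bX+\eta\sum A_i\succeq\bY
$$
for every $\eta$ and all axial tubes $A_i$ of these types. If all moving singular edges are parabolic with parameters in the disk $|s|<R$, then the types can be taken of the form $(0,s)$ with $0<|s|<R$.
\end{lem}
\begin{proof}
Push out the endpoints of all moving singular edges. Such an edge, with angle $2\pi k$, becomes a complete geodesic $\ell$ whose endpoints $x,p$ lie at the infinity of funnels. Apply a congruence so that the vertex at the $x$-end is static, and let $m$ be the motion of the other vertex. If we push generically, then $m$ fixes neither $x$ nor $p$. In the normal coordinate we have $m=m_{q,r}$, $p=\infty$ and $x=s\notin\{q,r\}$.

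Put $m'=m_{s,r}$. It is a dilation with fixed points $r$ and $x$, and it becomes $d_{r,s}$ when these are sent to $0$ and $\infty$. By \eqref{eqn:Quot}, $m^{-1}m'$ becomes $d_{q,s}$ when $r$ and $p$ are sent to $0$ and $\infty$. Put $(r,s)$ and $(q,s)$ on the list. The last assertion follows, since $s$ is close to the parameter of the original edge. We are going to give both ends of $\ell$ the motion $m'$.

Near each end of $\ell$ choose an ideal triangle $F$ that is crossed by $\ell$ and whose shadow from this end misses $r$. Its preimage in the funnel $L\times[0,\infty)$ is a $k$-fold branched cover of $F$, lying over a small $3k$-gon in $L$. Triangulate the rest of $L$ geodesically, with all corners and remaining cone points among the vertices. Over each triangle lies an ideal triangle in the funnel. Cut the funnel off along all these ideal triangles. Give the new vertices the motion of the vertex that was pushed out, using the same three frames on all $k$ sheets over $F$. The new faces are rigid. The old faces at this vertex were rigid, and they become rigid ideal polygons, which we triangulate. Rigid singular edges stay rigid.

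Let $N$ be a common multiple of all the numbers $k$. At each end of $\ell$, Lemma \ref{lem:Neck} gives a neck $(F,F')$, where $F'$ has motion $m'$ and surrounds a point arbitrarily close to this end. Call the two points $x'$ and $p'$, and give them the motion $m'$. A neighborhood of $\ell$ is a cyclic branched cover of a subset of $\H^3$. Replace it by the cover branched over the nearby geodesic $\ell'=x'p'$; this changes nothing elsewhere. At each end attach the $k$-fold cover, branched along $\ell'$, of the union of the neck and the rigid tetrahedron spanned by $F'$ and $x'$ or $p'$. The edge $\ell'$ is rigid. We obtain a block $B'$ without moving singular edges. Its additional moving faces form $k$-fold cyclic covers of the lateral surfaces of the necks.

It remains to close these surfaces. For each neck, let $Y_1,\dots,Y_N$ be its copies threading the corresponding $A_i$, and take the block $Q\setminus\bigcup Y_j$ of Lemma \ref{lem:Series}. In each $Y_j$ choose an arc from a front vertex to a back vertex. The sum of the linking numbers with these arcs, taken modulo $k$, defines an unbranched $k$-fold cover of this block. The core curve of the lateral surface of $Y_j$ has linking number $1$, and that of $A_i$ has linking number $N\equiv0$. So the moving faces of the cover form $k$ copies of the lateral surface of $A_i$ and $N$ copies of the $k$-fold cyclic cover of the lateral surface of the neck.

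Glue these covers to $N$ copies of $B'$. All lateral edges of the necks get the angle $2\pi$. Hence $N\bX+\sum k_iA_i\succeq N\bY$, and $N$ can be arbitrarily large.
\end{proof}

\subsection{Two tubes generate the others}
\begin{dfn}
A \emph{seed} is a sum $S=E+A$ with the following property, for some $R_0>0$. The tube $E$ has motion $m_{0,0}$ and is threaded by the geodesics from $s$ to $\infty$ for all $|s|<R_0$, and $A$ is an axial tube of type $(0,r)$ with $0<|r|<R_0$.
\end{dfn}

Fix a seed $S$. A tube $X$ is \emph{available} if $nS\succeq X$ for some $n$. A type is available if some axial tube of this type is. A number $s\in\C$ is \emph{good} if the geodesic from $s$ to $\infty$ threads an available tube with motion $m_{0,0}$.

\begin{lem}\label{lem:Types}
Let $R\ge R_0$, and let all $s$ with $|s|<R$ be good. Then the type $(0,r)$ is available whenever $0<|r|<R$.
\end{lem}
\begin{proof}
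The punctured disk is connected, and the claim holds at one of its points. So it suffices to prove, for distinct $q,r$ close to a given point $r_0$ of it, that $(0,r)$ is available if $(0,q)$ is. Let $A_q$ be an available axial tube of type $(0,q)$, and let $X$ be an available tube showing that $r_0$ is good.

Fix the positions of the vertices of an axial tube $Y$, and the triangles $\Pi_v$ of Lemma \ref{lem:Caps}, independently of $q$ and $r$. Give $Y$ the type $(q,r)$. As $d_{0,q}d_{q,r}=d_{0,r}$, Lemma \ref{lem:Change}(a) provides an axial tube $A_r$ of type $(0,r)$ with $A_q+Y\succeq A_r$.

In the normal coordinate \eqref{eqn:Coord} of a back vertex $v$, the triangle $\Pi_v$ lies within $O(|r-q|)$ of $q$. So if $q$ and $r$ are close to $r_0$, it threads $X$ and misses $0$. By \eqref{eqn:Quot}, we can change the motion from $m_{0,0}$ to $m_{r,0}$ by Lemma \ref{lem:Change}(b) with $c=0$, and then from $m_{0,r}$ to $m_{q,r}$ by Lemma \ref{lem:Change}(a) with $c=r$. This gives tubes $X_v$ as in Lemma \ref{lem:Caps} with $X+\frac16A_r+A_q\succeq X_v$. Therefore
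$$
3X+\tfrac12A_r+4A_q\succeq Y+A_q\succeq A_r ,
$$
and so $6X+8A_q\succeq A_r$.
\end{proof}

\begin{lem}\label{lem:Merge}
Under the same assumption, every triangle $\Pi$ in the disk $|s|<R$ threads an available tube with motion $m_{0,0}$.
\end{lem}
\begin{proof}
Choose static triangles $\Pi_1,\Pi_2$ in the disk with $\Pi\subset\inter\Pi_1$ and $\Pi_1\subset\inter\Pi_2$. Let $F'$ be a small triangle around $\infty$ with motion $m_{0,0}$. In this proof, tetrahedra have static front vertices in $\Pi_2$ and back vertices among those of $F'$. By compactness there is $\delta>0$ such that, for all small enough $F'$, every moving tetrahedron whose static part has diameter at most $\delta$ threads an available tube. Call such tetrahedra \emph{narrow}. Let $\cJ$ be the set of $c\in\cV$ for which there are narrow $T_j$ such that both $\sum\partial T_j+c$ and $\sum\partial T_j-c$ are sums of boundaries of tetrahedra. This is a subgroup of $\cV$.

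We claim that $\partial T\in\cJ$ if the static vertices of $T$ lie in $\Pi_1$. This is clear if $T$ is rigid or has one static vertex.

Suppose that $T$ has three static vertices and one moving vertex $p$. Fix a triangulation of $\Pi_2$ of mesh less than $\delta$. If $F'$ is small enough, then as seen from $p$ it is still a triangulation of a polygon that contains the base of $T$. This polygon has a second triangulation, with the same boundary vertices, in which the base of $T$ is a triangle. The cones from $p$ over the two triangulations have the same boundary in $\cV$. Hence $\partial T\in\cJ$.

Suppose that $T=xypp'$ has two static vertices $x,y$. Choose a generic static $z\in\Pi_1$ near the midpoint of $xy$. By the five-term relation and the previous case, it suffices to treat $xzpp'$ and $zypp'$. After finitely many such steps all tetrahedra are narrow. The claim is proved.

Triangulating the tube $X=(\Pi_1,F')$, we obtain $\sum\partial T_j-\partial X=\sum\partial T'_l$ with $T_j$ narrow. Let $T_j$ thread the available tube $Z_j$, and let $X'$ be a tube thinner than $X$ and threaded by $\Pi$. Take the tetrahedra $T'_l$ and the blocks of Lemma \ref{lem:Series} with boundaries $\partial Z_j-\partial T_j$ and $\partial X-\partial X'$. Glue all moving faces except those of the $Z_j$ and of $X'$. The result converts $2\sum Z_j$ into $2X'$. Its moving singular edges join points of $\Pi_2$ to points near $\infty$, so their parameters lie in the disk. They do not end at vertices of the $Z_j$ or of $X'$. By Lemmas \ref{lem:Remove} and \ref{lem:Types}, $X'$ is available.
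\end{proof}

\begin{prp}\label{prp:Seed}
For every elementary motion $m_{q,r}$, every triangle in $\C$ threads an available tube with this motion. Every tube whose motion fixes none of its back vertices is available. In particular, all axial tubes and the tubes of all seeds are available.
\end{prp}
\begin{proof}
Suppose that all $s$ with $|s|<R$ are good, where $R\ge R_0$, and let $0<|s|<\frac{\sqrt5}2R$. For the motion $w\mapsto w-2st$, the geodesic from $-1$ to $1$ has parameter $s$. It crosses the ideal triangle $F$ with vertices $\frac i2,-\frac i2,\infty$. Give $F$ the motion $w\mapsto w-st$. Let $F_-$ be a small static triangle around $-1$, and $F_+$ a small triangle around $1$ with motion $w\mapsto w-2st$.

Relative to $F$, the triangle $F_\pm$ moves by $w\mapsto w\mp st$. In the normal coordinate at $\pm1$, the vertices of $F$ are $s/(1+\frac i2)$, $s/(1-\frac i2)$ and $0$. They lie in the disk of radius $R$. By Lemmas \ref{lem:Merge} and \ref{lem:Series}, the tubes $(F_-,F)$ and $(F,F_+)$ are available. By Lemma \ref{lem:Series} with $n=2$, the number $s$ is good.

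By induction all numbers are good, so Lemmas \ref{lem:Types} and \ref{lem:Merge} hold for every $R$. The first assertion follows by applying Lemma \ref{lem:Change}(a) at most twice, passing from $m_{0,0}$ to $m_{r,0}$ and then to $m_{q,r}$. The second follows from the first and Lemma \ref{lem:Caps}. For the third, note that an endpoint of a threading geodesic is never a vertex of the tube.
\end{proof}

\section{Matching the moving faces}\label{sec:Octa}
Let $\cC\subset\cV$ be the convex cone generated by the boundaries of all blocks.

\begin{prp}\label{prp:Negative}
For every seed $S$ we have $-\partial S\in\cC$.
\end{prp}

Assume the contrary. Let $\cI$ be the subspace of all $c\in\cV$ such that $n\,\partial S\pm c\in\cC$ for some $n$. The function $c\mapsto\inf\{a\in\R\mid a\,\partial S-c\in\cC\}$ is then finite and sublinear on $\cI$, and it takes the values $\pm1$ at $\pm\partial S$. By the Hahn--Banach theorem there is a linear functional $\phi$ on $\cI$ with
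$$
\phi(\partial S)=1,\qquad\phi\ge0\ \text{ on }\ \cC\cap\cI .
$$
We write $\phi(B)$ for $\phi(\partial B)$. If a sum of elements of $\cC$ lies in $\cI$, then so does each term. So $\phi$ is defined on available tubes and, by Lemma \ref{lem:Series}, on the tetrahedra that thread them. It is monotone with respect to $\succeq$. We shall show that $\phi(S)=0$.

\subsection{A measure in the plane}
Let $q\ne r$, and let $p$ be a frame at $\infty$ with motion $m=m_{q,r}$. For a triangulated polygonal region $K\subset\C$ with static vertices, let $p*K$ be the sum of the tetrahedra with apex $p$ over its triangles. By Proposition \ref{prp:Seed}, $\phi(p*K)$ is defined. For a triangle $\Pi$, let $\psi_{q,r}(\Pi)$ be the infimum of $\phi(X)$ over the available tubes $X$ with motion $m$ threaded by $\Pi$.

\begin{lem}\label{lem:Measure}
There is a locally finite Borel measure $\mu$ on $\C$, independent of $q$, $r$ and $p$, such that
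$$
\mu(\inter K)\le\phi(p*K)\le\mu(K),\qquad
\mu(\inter\Pi)\le\psi_{q,r}(\Pi)\le\mu(\Pi).
$$
\end{lem}
\begin{proof}
First fix $q$, $r$ and $p$. If $K\subset\inter K'$, then the region between them can be triangulated, so $\phi(p*K)\le\phi(p*K')$. Take triangulations of $\C$ with mesh tending to $0$, and put the mass $\phi(p*\sigma)$ at the barycenter of each triangle $\sigma$. These measures are uniformly bounded on compact sets. Let $\mu$ be the weak limit of a subsequence. Comparing $K$ with the triangles that lie in its interior, and with those that meet it, gives the first pair of inequalities. Lemma \ref{lem:Series} gives $\phi(p*\Pi)\le\psi_{q,r}(\Pi)$, and so the third inequality.

For the fourth, let $\Pi'$ be a static triangle slightly larger than $\Pi$, and let it thread an available tube $Z$ with motion $m$. Consider tetrahedra $T$ with one or two vertices among those of $\Pi'$, whose other vertices are arbitrary frames with motion $m$. Call a point $p_0$ near $\infty$ \emph{regular} if $\phi(T)\to0$ as the positions of these other vertices tend to $p_0$. If $p_0$ is not regular, then for some side $xy$ of $\Pi'$ and some $n$, there are tetrahedra with $\phi(T)>1/n$ whose static vertices are among $x,y$ and whose moving vertices are arbitrarily close to $p_0$. For $N$ such points on distinct circles through $x$ and $y$, the tetrahedra can be chosen in disjoint wedges around the edge $xy$. The remark after Lemma \ref{lem:Series} then gives $N/n\le\phi(Z)$. So the points that are not regular lie on countably many circles.

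After moving $\Pi'$ by an element of the centralizer of $m$ close to the identity, we may therefore assume that $\infty$ is regular. Let $X=(\Pi',F')$, where $F'$ is small around $\infty$, and triangulate $X$ from a vertex $p_1$ of $F'$. As $F'$ shrinks, regularity and the five-term relation give
$$
\phi(X)=\phi(p_1*\Pi')+o(1)=\phi(p*\Pi')+o(1)\le\mu(\Pi')+o(1).
$$
Letting $\Pi'$ tend to $\Pi$ proves the fourth inequality.

Two locally finite measures coincide on an open set if they agree on all triangles in it whose boundaries are null for both. As $\psi_{q,r}$ does not involve $p$, the measure $\mu=\mu_{q,r}$ does not depend on $p$. By \eqref{eqn:Quot} and Lemma \ref{lem:Change}(b), applied in both directions, $\psi_{q,c}(\Pi)=\psi_{r,c}(\Pi)$ whenever $q,r,c$ are distinct and $c\notin\Pi$. So $\mu_{q,c}=\mu_{r,c}$ on $\C\setminus\{c\}$. Given a point $s$, we can pass from any unordered pair of indices to any other by changing one index at a time, always keeping an index different from $s$. Hence any two of the measures agree near $s$.
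\end{proof}

\subsection{The twisted octahedron}
\begin{lem}\label{lem:Zero}
The measure $\mu$ is zero.
\end{lem}
\begin{proof}
Let $\omega=e^{2\pi i/3}$ and $u=\delta e^{-11\pi i/12}$, where $\delta>0$ is small. In the $\zeta$-plane take static vertices $a_k=u\omega^k$, and vertices $b_k=\omega^k$ with motion $d=d_{q,r}$, for $k\in\Z/3$. The coherently oriented triangles
$$
a_0a_1a_2,\qquad a_{k+1}a_kb_k,\qquad a_{k+1}b_kb_{k+1},\qquad b_0b_2b_1
$$
bound a Sch\"onhardt octahedron $P$. In the Klein model, $P$ arises from a prism with lateral edges $a_{k+1}b_k$ by twisting one base through $\pi/4$. It is embedded because the twist is less than $\pi/3$, the value at which the edges $a_kb_k$ reach the axis.

Let $O$ be a static frame at $\infty$, and cone the faces of $P$ from $O$. The sign of each cone is the orientation of the face in the $\zeta$-plane. As $\im(u-u\omega)=\sqrt3\,\delta\sin\frac\pi{12}>0$, the four kinds of faces have the signs $+,-,+,-$ for small $\delta$. The first cone is rigid. Hence
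\begin{equation}\label{eqn:Octa}
\sum_k\partial T_k=\sum_k\partial T'_k+\partial P+\partial(Ob_0b_1b_2),
\end{equation}
where $T_k=Oa_{k+1}b_kb_{k+1}$ and $T'_k=Oa_ka_{k+1}b_k$, and all tetrahedra are regarded as blocks. Let $z(\zeta)$ be given by \eqref{eqn:Coord} with $v=1$, and consider the triangles
$$
\Delta=\bigl(q,z(u),z(u\omega)\bigr),\qquad\Delta'=\bigl(r,z(u),z(u\omega)\bigr).
$$
The tetrahedron $T'_k$ has one moving vertex, and its base in the normal coordinate is $\Delta'$. So $\phi(T'_k)\ge\mu(\inter\Delta')$, whatever the frame $O$.

We now bound $\phi(T_k)$. The triangle $a_{k+1}b_kb_{k+1}$ misses $0$, because the arguments of its vertices span the angle $11\pi/12$. Enclose it in a triangle $F$ with motion $d$ that also misses $0$ and has its vertices close to $\infty$. Let $H$ be the convex hull of $F,a_{k+1},b_k,b_{k+1}$. The convex polyhedron $H\cup O*F$ is obtained from $T_k$ by adding three vertices one at a time, that is, by attaching tetrahedra. So $\partial H+\partial(O*F)-\partial T_k\in\cC$.

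Apply the congruence $d^{-1}$ followed by $\zeta\mapsto a_{k+1}/\zeta$. It takes $H$ to a polyhedron whose only non-static vertex lies at $1$ and has motion $d$. The points $\infty,b_k,b_{k+1}$ go to $0,u\omega,u$. So in the normal coordinate $H$ is the cone over a polygon $K$, and $K$ tends to $\Delta$ as the vertices of $F$ tend to $\infty$. Given $\epsilon>0$, we can thus choose $F$ with $\phi(H)\le\mu(\Delta)+\epsilon$.

Next, after the congruence $d^{-1}$, a tetrahedron such as $O*F$ threads a dilated axial tube, so $\phi$ is defined on it. Let $g$ be a constant contraction $\zeta\mapsto\kappa\zeta$ so strong that the triangles $g^nF$, $n\ge0$, are disjoint. They lie in the interior of one large triangle $F^+$, so
$$
\sum_{n\ge0}\phi\bigl((g^{-n}O)*F\bigr)=\sum_{n\ge0}\phi(O*g^nF)\le\phi(O*F^+)<\infty .
$$
Replacing the frame $O$ by $g^{-n}O$ with $n$ large, we get $\phi(O*F)<\epsilon$ for all three values of $k$. Then $\phi(T_k)$ is defined and is at most $\mu(\Delta)+2\epsilon$. As $\epsilon$ is arbitrary, \eqref{eqn:Octa} yields
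\begin{equation}\label{eqn:Gain}
\mu(\inter\Delta')\le\mu(\Delta)\qquad\text{for all }q\ne r .
\end{equation}

The areas of these triangles are $\area\Delta=\alpha|r-q|^2$ and $\area\Delta'=\alpha'|r-q|^2$, where
$$
\alpha=O(\delta^2),\qquad\alpha'=\tfrac{\sqrt3}2\,\delta\sin\tfrac\pi{12}+O(\delta^2).
$$
Fix $\delta$ with $\alpha'>\alpha$, and let $U$ be a disk whose boundary is $\mu$-null. Keeping $r-q$ fixed, integrate \eqref{eqn:Gain} over $q\in U$. Divide by $|r-q|^2$ and let $r-q\to0$. By Fubini's theorem, $\alpha'\mu(U)\le\alpha\mu(U)$. Hence $\mu(U)=0$.
\end{proof}

\subsection{Closing up}
\begin{proof}[Proof of Proposition \ref{prp:Negative}]
By Lemmas \ref{lem:Measure} and \ref{lem:Zero}, all $\psi_{q,r}$ vanish. By Lemma \ref{lem:Caps}, $\phi$ vanishes on all axial tubes. Apply Lemma \ref{lem:Change}(a) to an axial tube with motion $m\colon z\mapsto(1-t)z$ and to $h\colon z\mapsto1+(z-1)/(1-t)$. We obtain a tube $E'$ with $\phi(E')=0$ that has motion $z\mapsto z-t$ and is threaded by the geodesic from $0$ to $\infty$. Exchange its windows and pass to the coordinate $1/z$. Up to congruence, $E'$ now has motion $m_{0,0}$ and is again threaded by the geodesic from $0$ to $\infty$.

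Adding an axial tube of type $(0,r)$ with $r$ small, we get a seed $S'$ with $\phi(S')=0$. By Proposition \ref{prp:Seed} for $S'$, we have $nS'\succeq S$ for some $n$. So $\phi(S)=0$, a contradiction.
\end{proof}

\begin{cor}\label{cor:Free}
There is a tube $E$ satisfying the hypothesis of Proposition \ref{prp:Double}.
\end{cor}
\begin{proof}
Choose seeds $S$ and $S'$ such that each tube of $S'$ threads the corresponding tube of $S$ and has the same motion. By Proposition \ref{prp:Negative}, $\partial S+\sum a_j\partial B_j=0$ for some blocks $B_j$ and some $a_j>0$. This is a linear system with integer coefficients, so the $a_j$ can be taken rational. Thus there is a block $B$ with $\partial B=-n\,\partial S$, where $n\ge1$.

Glue two copies of $B$ to $2n$ copies of the block of Lemma \ref{lem:Series} that converts $S$ into $S'$. The result converts $0$ into $2nS'$ and satisfies the hypothesis of Lemma \ref{lem:Remove}. So $\eta\sum A_i\succeq2nS'$ for certain axial tubes $A_i$ and every $\eta$. By Proposition \ref{prp:Seed}, $kS'\succeq\sum A_i$ for some $k$. Taking $\eta=n/k$ gives $0\succeq S'$. Let $E$ be the parabolic tube of $S'$.
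\end{proof}

\section{Cone angles in a prescribed interval}\label{sec:Angles}
By Proposition \ref{prp:Double} and Corollary \ref{cor:Free}, we have a bordered cone-manifold with a deformation supported in a compact set $W$. Outside $W$ we are free to rebuild it.

\subsection{Almost tangent disks}
We use the following result. An \emph{interstice} is a complementary region of a family of disks with disjoint interiors.

\begin{thm}[Brooks \cite{Bro85,Bro86}]\label{thm:Brooks}
Let four cyclically tangent disks bound a quadrilateral interstice. After an arbitrarily small perturbation of the disks that preserves the tangencies, finitely many disks can be packed into the interstice so that only triangular interstices remain.
\end{thm}

Let $L$ be a closed hyperbolic cone-surface. A \emph{ring} around a cone point of angle $\Theta$ is a cycle of $n$ equal, consecutively tangent disks whose centers are equally spaced at a small distance $\delta$ from the point. Here $n\ge4$ and $\Theta/n<\pi$. The centers span a regular $n$-gon.

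\begin{lem}\label{lem:Disks}
Given a ring around each cone point and $\epsilon>0$, the complement of the $n$-gons has a geodesic simplicial triangulation, with pairwise disjoint closed disks centered at its vertices, with the following properties. The vertices on the $n$-gons are the centers of the rings, and their disks are those of the rings, all shrunk by the same arbitrarily small amount. For each triangle and each $n$-gon, the circle orthogonal to its disks meets its sides at angles less than $\epsilon$.
\end{lem}
\begin{proof}
As in \cite{Bro86}, add small disks outside the rings until all interstices there are small and have three or four sides. A quadrilateral interstice contains a disk tangent to a pair of opposite sides. We can slide this disk until it touches whichever of the other two sides we choose. Inserting it leaves triangles and at most one quadrilateral, in which the chosen side has been replaced. Only finitely many disks fit between the same pair of sides, and then the other pair must be used. So after finitely many steps, every remaining quadrilateral has had all four sides replaced. Call the disks that bound these quadrilaterals \emph{special}. Two special disks are disjoint unless they are adjacent sides of the same quadrilateral.

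Shrink all non-special disks slightly. Then perturb the special disks by a much smaller amount, and pack the quadrilaterals by Theorem \ref{thm:Brooks}. Finally, shrink all disks by a still smaller amount. Join the centers of disks that were tangent at some stage. For three mutually tangent disks, or for a ring, the orthogonal circle is tangent to the sides of the polygon of centers. Each of our polygons is as close to this situation as we wish, since the triangles inside the quadrilaterals are affected only by the last step.
\end{proof}

\subsection{Tunnels and reflections}
\begin{prp}\label{prp:Angles}
Let $W$ be a compact subset of the non-singular interior of a bordered cone-manifold $D$, and let $J\subset(2\pi,\infty)$ be a non-empty open interval. Then a neighborhood of $W$ embeds isometrically into a bordered cone-manifold with all cone angles in $J$.
\end{prp}
\begin{proof}
For each singular segment $\ell$, of angle $\Theta$, choose $n$ and place rings in $\partial D$ around both endpoints, with centers in the same $n$ half-planes bounded by $\ell$. Apply Lemma \ref{lem:Disks} to $L=\partial D$. View the disks at the infinity of the funnel over $L$, where they bound disjoint planes. Over each triangle and each $n$-gon, attach to $D$ the truncated hyperideal pyramid whose vertices are the poles of $L$ and of these planes. Over an $n$-gon this pyramid is singular along the extension of $\ell$. The pyramids fit together along their sides. The new boundary consists of their bases, which meet each other at dihedral angles less than $2\epsilon$, and of truncation faces orthogonal to the bases.

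The poles of the $2n$ ring disks belonging to $\ell$ span a truncated prism with axis $\ell$. Its two ends are the bases of the pyramids over the $n$-gons, and its lateral faces are planar by symmetry. Inside $D$ the prism stays within $O(\delta)$ of $\ell$. So for small $\delta$ these prisms are disjoint from each other and from $W$. Remove them. The middle cross-section of a prism is a small regular $n$-gon with central angles $\Theta/n$, orthogonal to the lateral edges. So the complement of the prism has dihedral angles
$$
\pi+\Theta/n+o(1)\qquad(\delta\to0)
$$
at these \emph{tunnel edges}. We obtain a compact non-singular hyperbolic manifold $Q\supset W$ with polyhedral boundary. From now on, faces and edges exclude the truncation faces and their sides. The dihedral angles $\theta_e$ at edges other than tunnel edges lie in $(0,2\epsilon)$. No face is adjacent to itself, and two faces share at most one edge.

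Choose integers $k_e\ge2$ for the edges. Let $\Gamma$ be the Coxeter group with a generator $\sigma_f$ for each face and the relation $(\sigma_f\sigma_{f'})^{k_e}=1$ for each edge $e=f\cap f'$. We may also take $k_e=1$ for all tunnel edges, by using a single generator for all faces of a tunnel. This is possible because any other face shares at most one edge with the tunnel. In both cases $\sigma_f\sigma_{f'}$ has order exactly $k_e$. By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup $\Gamma_0$ of finite index that consists of words of even length. Take a copy of $Q$ for each $\gamma\in\Gamma/\Gamma_0$, and glue the copies $\gamma$ and $\gamma\sigma_f$ along $f$. The result is a bordered cone-manifold containing $W$, with cone angles $2k_e\theta_e$. Its boundary is made of the truncation faces.

We apply this construction twice. First choose an integer $k\ge1$ and $\beta\in(0,\pi)$ with $2k(\pi+\beta)\in J$. This is possible because the union of the intervals $(2k\pi,4k\pi)$ is dense in $(2\pi,\infty)$. In the first application take all $k_e$ very large. Then all cone angles $\Theta$ of the result are very large, and in the second application we can choose each $n$ so that $\Theta/n$ is as close to $\beta$ as we wish. Put $k_e=k$ at the tunnel edges. For small $\delta$ their cone angles lie in $J$. Finally, for small $\epsilon$, at each remaining edge there is $k_e\geq 2$ with $2k_e\theta_e\in J$.
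\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} and Corollary \ref{cor:B}]
Take $D$, $W$ and $g_t$ from Proposition \ref{prp:Double} and Corollary \ref{cor:Free}. Apply Proposition \ref{prp:Angles}, and let $M$ be the double of the result along its boundary. The singular segments close up to a link $\Sigma$ with cone angles in $J$. Replace the metric on one copy of $W$ by $g_t$. This gives (1) and (2).

The squared traces of the holonomy of $M\setminus\Sigma$ form a countable set which, up to complex conjugation, is an isometry invariant. One of them is a continuous function of $t$ that is non-constant on every neighborhood of $0$. This gives (3).

So $(M,g_0)$ is not locally rigid, and $(M,g_t)$ is not infinitesimally rigid at any $t$ where this squared trace has non-zero derivative. An open interval not contained in $(0,2\pi)$ contains an open subinterval of $(2\pi,\infty)$, so Corollary \ref{cor:B} follows from this and \cite{HK98}.
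\end{proof}

\end{document}
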